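\documentclass[english,aps,manuscript]{revtex4}
\usepackage[T1]{fontenc}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{babel}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ve}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\begin{document}

\title{Quadrupole instability of every multi-charged vortex in a large
condensate and its removal by a Gaussian potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study multi-charged vortices in quasi-2D Bose-Einstein condensates using
the full Bogoliubov equations. For an untrapped condensate, with or without a
repulsive beam on the vortex core, we prove that the number of exponentially
growing modes of each angular symmetry equals the number of directions in
which the energy decreases. In the absence of a beam, a vortex of any charge
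$\ell\geq2$ therefore has a growing quadrupole mode, and a growing $m$-fold
mode for each $m$ between $2$ and $\ell$. These modes persist in a harmonic
trap for all sufficiently strong interactions, so the stability windows found
numerically must come to an end. We also obtain the stability diagram for a
static Gaussian potential in the limit of a large cloud. Apart from a marginal
case, the beam removes the instability if and only if it makes the vortex
energetically stable. A peak of at most half the chemical potential fails for
every width, whereas a high enough peak succeeds for any given width.
\end{abstract}
\maketitle

\section{Introduction}

A vortex of charge $\ell\geq2$ in a Bose-Einstein condensate can lower its
energy by splitting \cite{OS,Seiringer}, and such splitting has been observed
\cite{Shin}. Since the Gross-Pitaevskii equation (GPE) conserves energy, this
does not imply that a small perturbation grows. Exponential growth, or
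dynamical instability, requires a Bogoliubov mode with complex frequency.

Teles, dos Santos and Bagnato \cite{Teles} treated this problem with a
Thomas-Fermi trial function that allows breathing and quadrupole deformations.
They found an unstable quadrupole mode for the charges they examined. For
$\ell=2$ and $4$ they also mapped the heights at which a Gaussian potential,
with a width of the order of the core, suppresses this mode.

Numerical solutions of the Bogoliubov equations show that the question is
delicate. In a harmonic trap, stable and unstable windows alternate as the
interaction increases \cite{Pu,KO,LN,KP}. For the untrapped fluid, early
simulations suggested that the vortex might live indefinitely \cite{AS}.
Jonsson \emph{et al.} \cite{JOST} later obtained the instability of the doubly
charged vortex and computed its complex eigenvalue, leaving higher charges as
an expected extension. Takeuchi \emph{et al.} \cite{TKK} found the small
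growth rate $0.0024\,\mu/\hbar$ for $\ell=2$, and saw the windows close in a
large disk. Giacomelli and Carusotto \cite{GC} continued the computation up to
$\ell=10$, with rates that decrease with the charge. They and Patrick
\emph{et al.} \cite{Patrick} explained the growth as emission of sound by a
core mode of negative energy. Stabilization by a central beam was studied
numerically in Refs.~\cite{Simula,KM,Law}.

On the mathematical side, del Pino \emph{et al.} \cite{dP} recently counted the
directions of negative energy for $\ell=2$ and $3$, and Rens \cite{Rens} gave a
computer-assisted count for $4\leq\ell\leq8$. The linearized dynamics has been
analyzed in detail for rotationally symmetric perturbations of the singly
charged vortex \cite{CGP,LSS}. General index theorems \cite{CP,LZ} do not turn
the energy counts into an instability. They allow a negative direction to be
carried by a localized mode of real frequency, that is, a core mode whose
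coupling to sound happens to vanish. Such modes are usually dealt with by a
genericity assumption \cite{CPV}.

Here we prove that they do not exist. For every $\ell\geq2$ this leads to the
following results:
\begin{itemize}
\item In an untrapped condensate with any localized, radially nonincreasing
repulsive potential, or with none, the number of growing modes with $m$-fold
symmetry equals the number of negative-energy directions with that symmetry.
\item Without a beam, or with a Gaussian beam of any width and peak at most
$\mu/2$, there is a growing mode for each $m=2,\ldots,\ell$.
\item All these modes persist in a harmonic trap once the cloud is large
enough, with growth rates asymptotically proportional to $\mu$.
\item For a Gaussian beam of fixed height and width, in units of $\mu$ and of
the healing length, the stability of all large clouds is decided by the sign of
one number $\Lambda$, provided $\Lambda\neq0$. This number is the minimum of an
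energy quotient, and it is positive for a high enough beam.
\end{itemize}
We claim no priority for the instability of the free doubly charged vortex. To
our knowledge, the exact count, the instability for all charges, and the
statements about the trap and the beam have not been proved before.

Section \ref{sec:model} sets up the Bogoliubov problem. In section
\ref{sec:core} we derive an inequality for the vortex core, which is used in
section \ref{sec:real} to exclude localized modes of real frequency. Section
\ref{sec:count} counts the unstable modes, and section \ref{sec:trap} restores
the trap and gives the stability diagram. Estimates for the stationary profile
are collected in Appendix \ref{sec:A}.

\section{Quasi-2D condensate and its excitations}
\label{sec:model}

For atoms of mass $m_a$ and a wave-function normalized to unity, the quasi-2D
GPE is \cite{Teles}
\begin{equation}
i\hbar\partial_t\Phi=\left[-\frac{\hbar^2\nabla^2}{2m_a}
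+\frac12m_a\omega_\rho^2\rho^2+V_G(\rho)
+\frac{2\sqrt{2\pi}\,\hbar^2\gamma}{m_a}|\Phi|^2\right]\Phi ,
\end{equation}
where $\gamma=Na_s/d_z>0$ is the interaction parameter and $V_G$ is the
potential of the beam. We remove the factor $e^{-i\mu t/\hbar}$, measure time in
units of $\hbar/\mu$ and length in units of the healing length
$\hbar/\sqrt{2m_a\mu}$, and rescale the amplitude. This gives
\begin{equation}
i\partial_t\psi=\left[-\nabla^2+\ve^2r^2+P(r)+|\psi|^2-1\right]\psi,\qquad
\ve=\frac{\hbar\omega_\rho}{2\mu},\qquad P=\frac{V_G}{\mu},
\end{equation}
with $\int|\psi|^2d^2r=4\sqrt{2\pi}\gamma$. We allow any radial Schwartz
function $P$ on the plane with $P'(r)\leq0$. The main example is
\begin{equation}
P(r)=P_0e^{-r^2/d^2},\qquad P_0\geq0. \label{eq:gauss}
\end{equation}

From now on $\Delta=\partial_r^2+r^{-1}\partial_r$. An integral written without
limits means $\int_0^\infty\cdots r\,dr$, and $\langle\cdot,\cdot\rangle$ and
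$\|\cdot\|$ refer to this measure. The central vortex is
$\psi=f(r)e^{i\ell\theta}$, where $0<f\leq1$ and
\begin{equation}
Lf=0,\qquad L=-\Delta+\frac{\ell^2}{r^2}+\ve^2r^2+P+f^2-1. \label{eq:f}
\end{equation}
For $\ve>0$ the profile $f=f_\ve$ has finite energy. Multiplying
(\ref{eq:f}) by $f$ and integrating, we find
$\int f^2\leq\int(2-\ve^2r^2-f^2)f^2\leq\frac14\int(2-\ve^2r^2)_+^2$, that is,
\begin{equation}
4\sqrt{2\pi}\,\gamma\leq\frac{2\pi}{3\ve^2}. \label{eq:mass}
\end{equation}
Strong interaction thus forces $\ve$ to be small. We show in Appendix
\ref{sec:A} that, at fixed $P$, $f_\ve$ converges locally uniformly as
$\ve\to0$ to the unique profile with $\ve=0$. The latter behaves as
$f=cr^\ell[1+O(r^2)]$ at the origin, with $c>0$, while $1-f$, $f'$ and $f''$ are
$O(r^{-2})$ at infinity. We call it $F$ when $P=0$. It is known that $F'>0$
\cite{HH,CET}.

We will often use the following identity, valid for $g>0$ and real $\phi$:
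\begin{equation}
rg^2\phi'^2=r\left[(g\phi)'\right]^2+r\frac{\Delta g}{g}(g\phi)^2
-\left(rgg'\phi^2\right)'. \label{eq:gs}
\end{equation}
Upon integration it shows that any operator $T=-\Delta+W(r)$ is bounded below by
the function $(Tg)/g$. In particular $L\geq0$. Such inequalities refer to
quadratic forms on smooth functions with compact support in $(0,\infty)$, and
they extend by density.

Inserting
$\psi=e^{i\ell\theta}[f+ue^{i(m\theta-\omega t)}
+\bar ve^{-i(m\theta-\bar\omega t)}]$
and linearizing, we get the Bogoliubov equations
\begin{equation}
(M-\Omega)u+f^2(u+v)=0,\qquad(M+\Omega)v+f^2(u+v)=0, \label{eq:uv}
\end{equation}
where
\begin{equation}
M=L+\frac{m^2}{r^2},\qquad\Omega(r)=\omega-\frac{2\ell m}{r^2}.
\end{equation}
It suffices to take $m\geq0$, and the quadrupole sector is $m=2$. For the
density and phase amplitudes $a=u+v$ and $b=v-u$, the equations read
\begin{equation}
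Ma=-2f^2a-\Omega b,\qquad Mb=-\Omega a. \label{eq:ab}
\end{equation}

We identify $w=(u,v)$ with the pair
$(ue^{i(m+\ell)\theta},ve^{i(m-\ell)\theta})$ on the plane. The gradient
$\nabla w$ and the Sobolev spaces $H^s$ refer to this pair, for which the
equations have smooth coefficients. With $\sigma_3=\mathrm{diag}(1,-1)$,
Eq.~(\ref{eq:uv}) is $\cL w=\omega w$, where $\cL=\sigma_3\cH$ and $\cH$ is the
operator of the energy form
\begin{align}
Q(w)&=\int\left[|\nabla w|^2+(\ve^2r^2+P+f^2-1)|w|^2+f^2|a|^2\right]
\label{eq:Q}\\
&=\Big\langle u,\Big(M+\frac{2\ell m}{r^2}\Big)u\Big\rangle
+\Big\langle v,\Big(M-\frac{2\ell m}{r^2}\Big)v\Big\rangle+\|fa\|^2.
\label{eq:Q2}
\end{align}
A growing mode is a square-integrable eigenvector with $\im\omega>0$, and we
count these modes with algebraic multiplicity. We denote by $n_m$ the largest
dimension of a subspace on which $Q<0$ when $\ve=0$.

A sector with $Q\geq0$ has no growing mode. Indeed,
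$Q(w)=\omega\langle w,\sigma_3w\rangle$ forces $Q(w)=0$ for nonreal $\omega$, and
then $Q\geq0$ gives $\cH w=0$. By (\ref{eq:Q2}) this settles the sectors $m=0$
and $m\geq2\ell$.

We also need to know that negative energy is confined to the core. Suppose that,
for some $R\geq1$,
\begin{equation}
L+2f^2\geq\frac{8\ell^2}{r^2}\quad\text{on functions supported in }r\geq R.
\label{eq:outer}
\end{equation}
For $w$ with such support we have
\begin{equation}
2Q(w)=\langle a,(M+2f^2)a\rangle+\langle b,Mb\rangle
-4\ell m\re\int\frac{\bar ab}{r^2}. \label{eq:Qab}
\end{equation}
Since $4\ell m|ab|\leq8\ell^2|a|^2+\frac12m^2|b|^2$, it follows that
$Q(w)\geq\frac12m^2\int|w|^2/r^2$. Now let $\chi_1=\cos\vartheta$ and
$\chi_2=\sin\vartheta$, where $\vartheta=\delta\ln(r/R)$ for
$R\leq r\leq Re^{\pi/2\delta}$ and $\vartheta$ is constant on either side. For
general $w$ one has
$Q(w)=Q(\chi_1w)+Q(\chi_2w)-\int\vartheta'^2|w|^2$. Hence, for $m\geq1$,
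\begin{equation}
Q(w)\geq Q(\chi_1w)+\tfrac12\|\chi_2w\|_*^2-2\delta^2\|w\|_*^2,\qquad
\|w\|_*^2=\int\frac{|w|^2}{1+r^2}. \label{eq:loc}
\end{equation}

\section{Bounding the energy in the vortex core}
\label{sec:core}

In this section and the next two we set $\ve=0$. We begin with a pointwise bound
for the free vortex,
\begin{equation}
2F^2+\frac{\ell^2}{r^2}\geq1. \label{eq:F}
\end{equation}
The left side diverges at the origin and tends to $2$ at infinity, so it is
enough to check (\ref{eq:F}) at a critical point $r_1$. Put $F_1=F(r_1)$ and
$k=r_1F'(r_1)/F_1>0$. The condition for a critical point is
$\ell^2=2kr_1^2F_1^2$. We integrate (\ref{eq:gs}) over $(0,r_1)$ with $g=F$ and
$g\phi=(r/r_1)^{2k}$. The gradient term equals $k$ and cancels the boundary
term. Using $F\leq F_1$ in the remaining term, we get
\begin{equation}
0\leq\frac{\ell^2}{4k}-\frac{(1-F_1^2)r_1^2}{4k+2}.
\end{equation}
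Thus $(1-F_1^2)r_1^2\leq\ell^2+\ell^2/2k=\ell^2+r_1^2F_1^2$, which is
(\ref{eq:F}).

To include the beam, we compare $f$ with the rescaled free profiles
$F_\lambda(r)=\lambda F(\lambda r)$. These satisfy
$\Delta F_\lambda=(\ell^2/r^2+F_\lambda^2-\lambda^2)F_\lambda$. With
$\zeta=f/F_\lambda$ and $J=rF_\lambda^2\zeta'$, we have
\begin{equation}
J'=rF_\lambda^2\zeta S,\qquad S=P-1+\lambda^2+F_\lambda^2(\zeta^2-1),
\end{equation}
together with $J(0)=0$ and $S(\infty)=0$.

We claim that $\zeta'\geq0$ wherever $\zeta\leq1$. Suppose instead that
$\zeta(r_2)\leq1$ and $\zeta'(r_2)<0$, and let $(r_-,r_+)$ be the maximal
interval around $r_2$ on which $\zeta'<0$. Since $J(r_-)=0>J(r_2)$, there is
$r_3\in(r_-,r_2)$ with $S(r_3)<0$. For $r_2\leq r<r_+$ we have
$\zeta(r)\leq\min\{1,\zeta(r_3)\}$. As $F_\lambda$ increases and $P$ does not,
this gives $S(r)\leq S(r_3)$. Therefore $J$ keeps decreasing, $r_+=\infty$, and
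$S(\infty)<0$, a contradiction. In particular
$\tilde\zeta=\min\{\zeta,1\}$ is nondecreasing.

Fix any $r_1>0$ and choose $\lambda$ so that $F_\lambda(r_1)=f(r_1)$. Then
$\zeta\geq1$ for $r\geq r_1$. For each $\lambda'>\lambda$ the ratio
$f/F_{\lambda'}$ is below $1$ at $r_1$, hence on all of $(0,r_1]$. Letting
$\lambda'\to\lambda$ gives $\zeta\leq1$ there. Also $\zeta'(r_1)\geq0$, and since
$r_1$ is arbitrary,
\begin{equation}
f'>0\quad\text{on }(0,\infty). \label{eq:mono}
\end{equation}

Set $\beta=\ell^2/r_1^2+2f(r_1)^2$. By (\ref{eq:F}), $\beta\geq\lambda^2$. We
have $f=\tilde\zeta F_\lambda$ for $r\leq r_1$. For $r\geq r_1$ we have
$f\geq\tilde\zeta F_\lambda$ and $\beta\geq\ell^2/r^2$. Using (\ref{eq:gs}) first
with $g=f$ and then with $g=F_\lambda$, we obtain for a real test function $\phi$
\begin{align}
\Big\langle f\phi,\Big(L-\frac{\ell^2}{r^2}+\beta\Big)f\phi\Big\rangle
&=\int f^2\Big[\phi'^2+\Big(\beta-\frac{\ell^2}{r^2}\Big)\phi^2\Big]\nonumber\\
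&\geq\int\tilde\zeta^2F_\lambda^2
\Big[\phi'^2+\Big(\beta-\frac{\ell^2}{r^2}\Big)\phi^2\Big]\nonumber\\
&=\int\tilde\zeta^2\Big\{[(F_\lambda\phi)']^2
+(F_\lambda^2+\beta-\lambda^2)F_\lambda^2\phi^2\Big\}\nonumber\\
&\quad+\int(\tilde\zeta^2)'F_\lambda F_\lambda'\phi^2\;\geq\;0.
\label{eq:beta}
\end{align}

Finally, take real $\omega$, $m\geq1$ and $0<q\leq1$, and put
$s=\max\{2q\ell m-m^2,0\}/\ell^2$. Then $s\leq q^2$ and $s\ell^2\leq2q\ell m$.
Combining $L\geq0$ with (\ref{eq:beta}),
\begin{equation}
M+q\Omega\geq(1-s)L+s\Big(L-\frac{\ell^2}{r^2}\Big)+q\omega
\geq q\omega-s\beta\geq q\left[\Omega(r_1)-2qf(r_1)^2\right].
\end{equation}
Taking the supremum over $r_1$, we arrive at the inequality we need:
\begin{equation}
M+q\Omega\geq0\qquad\text{whenever}\qquad
0<q\leq\min\Big\{1,\ \sup_r\frac{\Omega}{2f^2}\Big\}. \label{eq:key}
\end{equation}

\section{Absence of localized modes with real frequency}
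\label{sec:real}

Let $m\geq1$, and suppose that (\ref{eq:uv}) has a solution $0\neq w\in H^1$ with
real $\omega\neq0$. We will follow it inward from infinity and reach a
contradiction.

At large $r$ the vector $Y=\sqrt r\,(a,b)^T$ obeys
\begin{equation}
Y''=\left[\begin{pmatrix}2&\omega\\ \omega&0\end{pmatrix}+O(r^{-2})\right]Y.
\end{equation}
The constant matrix has the positive eigenvalue $\kappa^2=1+\sqrt{1+\omega^2}>2$
and a negative eigenvalue $-p^2$. The associated first-order system has four
distinct exponents $\pm\kappa,\pm ip$, and its perturbation is integrable. By
Levinson's theorem \cite{CL}, it has a basis of solutions that are asymptotic to
the four unperturbed ones. Only multiples of the decaying solution are square
integrable. We may therefore take $w$ real, with
\begin{equation}
(a,b)=r^{-1/2}e^{-\kappa r}\left[(\kappa^2,\omega)+o(1)\right],
\label{eq:asym}
\end{equation}
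and with exponentially decaying derivatives.

We use two observations.
\begin{itemize}
\item[(A)] Let $T=-\Delta+W\geq0$, and let $y$ be a linear combination of $a$ and
$b$. If $y>0$, $Ty\leq0$ and $Ty\not\equiv0$ on $(r_0,\infty)$, with $r_0>0$, then
$y(r_0)>0$. Otherwise $y$, extended by zero to $r<r_0$, would have
$\langle y,Ty\rangle<0$.
\item[(B)] It is impossible that $u>0$ and $Mu<0$ for all $r>0$. Indeed, $u'$ and
$u/r$ are square integrable, so that $\langle u,Mu\rangle\geq0$.
\end{itemize}
Recall from (\ref{eq:uv}) that $Mu=\Omega u-f^2a$.

Suppose first that $\omega<0$, so that $\Omega<0$ everywhere. Both $a$ and $-b$
are positive at large $r$. As long as they are positive, (\ref{eq:ab}) gives
$Ma<0$ and $M(-b)<0$. By (A), the product $ab$ cannot have a largest zero.
Hence $u=(a-b)/2>0$ and $Mu<0$ everywhere, against (B).

Now let $\omega>0$. Then $\Omega$ is negative inside and positive outside the
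radius $r_c=\sqrt{2\ell m/\omega}$. The same argument, applied to $a$ and $b$ in
the outer region, gives
\begin{equation}
a>0,\quad b>0\qquad\text{for }r\geq r_c. \label{eq:out}
\end{equation}
Define $q=\sup_r\Omega/2f^2$. Letting $r\to\infty$ shows that $q\geq\omega/2$.
There are two cases.

\emph{The case $q<1$.} Let $y=qa-b$. Since $\omega/\kappa^2<\omega/2\leq q$,
Eq.~(\ref{eq:asym}) shows that $y>0$ at large $r$. From (\ref{eq:ab}),
\begin{align}
My&=(\Omega-2qf^2)a-q\Omega b
=-2qf^2a+\Omega\left[(1-q^2)a+qy\right],\label{eq:My}\\
(M+q\Omega)a&=-2f^2a+\Omega y.\label{eq:Ma}
\end{align}
Suppose that $ay$ has a largest zero $r_0>0$, and consider $r>r_0$. Where
$r\leq r_c$, the last expressions in (\ref{eq:My}) and (\ref{eq:Ma}) are
negative. Where $r>r_c$, we have $0<\Omega\leq2qf^2$, $b>0$ and $y<qa$. There the
middle expression in (\ref{eq:My}) is negative, and (\ref{eq:Ma}) is at most
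$-2(1-q^2)f^2a<0$. The operator $M$ is nonnegative, and so is $M+q\Omega$ by
(\ref{eq:key}). Observation (A) then gives $y(r_0)>0$ and $a(r_0)>0$, so no such
zero exists.

It follows that $2u=(1-q)a+y>0$ everywhere. For $r\leq r_c$ clearly $Mu<0$. For
$r>r_c$ we have $u<a/2$ by (\ref{eq:out}), so that $Mu\leq-(1-q)f^2a<0$. This
contradicts (B).

\emph{The case $q\geq1$.} Here (\ref{eq:key}) gives $M+\Omega\geq0$. Let
$\tilde a=\min\{a,0\}$ and $\tilde b=\min\{b,0\}$, which vanish for $r\geq r_c$.
Let $\tilde w=(\tilde u,\tilde v)$, with $\tilde u=(\tilde a-\tilde b)/2$ and
$\tilde v=(\tilde a+\tilde b)/2$. The bounds $|\tilde u|\leq|u|$ and
$|\tilde v|\leq|u|+|v|$ control the centrifugal terms, so $\tilde w\in H^1$.

Consider the bilinear form
$\cE(\cdot,\cdot)=Q(\cdot,\cdot)-\omega\langle\cdot,\sigma_3\cdot\rangle$. The
Bogoliubov equations give $\cE(w,\tilde w)=0$. In $\cE(w-\tilde w,\tilde w)$ only
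the terms coupling $a$ to $b$ survive, so
\begin{equation}
\cE(w-\tilde w,\tilde w)
=\frac12\int\Omega\left[(a-\tilde a)\tilde b+(b-\tilde b)\tilde a\right]\geq0,
\end{equation}
because $\Omega\leq0$ on the support of $\tilde w$. Consequently
\begin{equation}
0\geq\cE(\tilde w,\tilde w)=\langle\tilde u,(M-\Omega)\tilde u\rangle
+\langle\tilde v,(M+\Omega)\tilde v\rangle+\|f\tilde a\|^2
\geq m^2\|\tilde u/r\|^2+\|f\tilde a\|^2 .
\end{equation}
Thus $\tilde w=0$, which means that $a$, $b$ and $v$ are nonnegative everywhere.
By (\ref{eq:uv}) and (\ref{eq:out}),
$\langle v,(M+\Omega)v\rangle=-\int f^2av<0$. This contradicts $M+\Omega\geq0$.

We conclude that \emph{for $m\geq1$ the untrapped vortex has no localized mode
with a nonzero real frequency, whatever its charge and whatever the admissible
potential $P$}.

\section{Number of growing modes and instability of the quadrupole mode}
\label{sec:count}

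We use Pontryagin's invariant subspace theorem \cite{Pontryagin,IKL}, as is done
for other Hamiltonian systems in Refs.~\cite{CP,LZ}. Consider a Hilbert space
carrying a Hermitian form that is represented by a bounded, boundedly invertible
operator with $n<\infty$ negative directions. The theorem states that an operator
which is self-adjoint with respect to this form has an $n$-dimensional invariant
subspace in its domain, on which the form is nonpositive and all eigenvalues
satisfy $\im\omega\geq0$. Since phonons have no gap, we must choose the space
with care and examine $\omega=0$ separately.

Let $m\geq1$. As $f\to1$, condition (\ref{eq:outer}) holds for large $R$. Take
$\delta=1/4$ in (\ref{eq:loc}), and choose a smooth radial function
$K\geq2\chi_1^2$ with compact support. Since $Q(\chi_1w)\geq-\|\chi_1w\|^2$,
\begin{equation}
Q_+(w):=Q(w)+\int K|w|^2\geq\tfrac38\|w\|_*^2 .
\end{equation}
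By (\ref{eq:Q}) and $P+f^2-1=O(r^{-2})$, the form $Q_+$ is then equivalent to
$\|\nabla w\|^2+\|w\|_*^2+\|fa\|^2$. Let $X$ be the completion of $H^1$ with the
inner product $Q_+$. The difference $Q_+-Q$ is compact on $X$ by Rellich's
theorem. Hence $n_m$ is finite, the null space
$\cN=\{w\in X:Q(\cdot,w)=0\}$ has finite dimension, and $Q$ on $X/\cN$ is a form of
the required kind with $n=n_m$.

Let $m\geq2$ and $w\in\cN$. Then $w$ is smooth, the functions $a$, $b'$ and $b/r$
are square integrable at infinity, and $Mb=2\ell ma/r^2$. We multiply this
equation by $h^2\bar b$, where $h=\min\{r,r_1\}$, and integrate. Using $L\geq0$ and
$|h'|\leq h/r$, we get
\begin{equation}
2\ell m\re\int\frac{h^2}{r^2}\bar ba
=\langle hb,Mhb\rangle-\int h'^2|b|^2\geq(m^2-1)\|hb/r\|^2 .
\end{equation}
Thus $\|hb/r\|\leq2\ell m\|a\|/(m^2-1)$ for all $r_1$. Letting $r_1\to\infty$, we
find that $b$ is square integrable, so $w\in H^3$ by elliptic regularity, and
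\begin{equation}
\langle w,\sigma_3w\rangle=-\re\int\bar ba\leq-\frac{m^2-1}{2\ell m}\|b\|^2<0
\qquad(0\neq w\in\cN). \label{eq:zero}
\end{equation}
The last inequality is strict because $b=0$ implies $a=0$.

Next we realize $\cL$ on $X$. On $H^1$, the operator $\sigma_3(\cH+K)$ is a
bounded perturbation of $-\sigma_3\nabla^2$, with domain $H^3$. Its evolution group
conserves $Q_+$, and therefore extends to a unitary group on $X$. By Stone's
theorem the generator of the extension is self-adjoint in $X$, and the dense
invariant subspace $H^3$ is a core. Subtracting $\sigma_3K$, which is bounded on
$X$, defines $\cL$ on $X$. It acts as $\sigma_3\cH$ in the sense of distributions,
and $\cL\pm i\tau$ is onto for large $\tau$. It is symmetric with respect to $Q$,
since $Q(w_1,\cL w_2)=\langle\cH w_1,\sigma_3\cH w_2\rangle$ on the core. As $\cL$
annihilates $\cN$, it passes to $X/\cN$. There, symmetry and surjectivity make it
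self-adjoint with respect to $Q$.

Eigenvectors in $X$ with $\omega\neq0$ are ordinary modes. Indeed, $w\in X$
implies $\cH w\in H^{-1}$, so $w=\sigma_3\cH w/\omega\in H^{-1}$. Together with
$\nabla w\in L^2$ this gives $w\in H^1$, and then $w\in H^3$. The same holds for
generalized eigenvectors by induction. Passing to the quotient does not change
nonzero eigenvalues or their multiplicities, since $\cL-\omega$ is invertible on
$\cN$.

Pontryagin's theorem now provides $n_m$ eigenvalues with $\im\omega\geq0$. By
section \ref{sec:real}, none of them is real and nonzero. If one of them were
zero, there would be $w\notin\cN$ with $\cH w=\sigma_3w_0$ and $w_0\in\cN$. Then
$0=Q(w_0,w)=\langle w_0,\sigma_3w_0\rangle$, so $w_0=0$ by (\ref{eq:zero}), and
$w\in\cN$ after all. Hence there are at least $n_m$ growing modes. Conversely,
symmetry of $\cL$ implies that $Q$ vanishes on the span of all generalized
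eigenvectors with $\im\omega>0$. Such a subspace of $X/\cN$ has dimension at most
$n_m$. Therefore
\begin{equation}
\text{number of growing modes in sector }m\;=\;n_m. \label{eq:count}
\end{equation}

It remains to treat $m=1$ and to find negative directions. For both purposes we
take the deformation used in Ref.~\cite{Seiringer},
\begin{equation}
a_m=r^{1-m}f',\qquad b_m=\ell r^{-m}f.
\end{equation}
Equation (\ref{eq:f}) and its derivative,
$(L+2f^2+r^{-2})f'=(2\ell^2r^{-3}-P')f$, give
\begin{align}
Mb_m-\frac{2\ell m}{r^2}a_m&=0,\nonumber\\
(M+2f^2)a_m-\frac{2\ell m}{r^2}b_m
&=-r^{-m}\left[2(m-1)(1-P-f^2)+rP'\right]f. \label{eq:trial}
\end{align}

For $m=1$ this is the translation mode, whose components are positive by
(\ref{eq:mono}). As in the case without a beam \cite{OS,dP}, we use $g=a_1$ and
$g=b_1$ to bound the two diagonal terms of (\ref{eq:Qab}). This yields
\begin{equation}
2Q(w)\geq\int\frac{2\ell a_1b_1}{r^2}\Big|\frac a{a_1}-\frac b{b_1}\Big|^2
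+\int\frac{|P'|f}{f'}|a|^2\geq0\qquad(m=1). \label{eq:m1}
\end{equation}
So (\ref{eq:count}) holds for all $m\geq0$, both sides being zero for $m=0,1$.

For $2\leq m\leq\ell$, the corresponding $w_m$ has $u=O(r^{\ell-m+2})$ and
$v=O(r^{\ell-m})$ at the origin, and decays as $r^{-m}$. It belongs to $H^1$, and
integration by parts produces no boundary terms. By (\ref{eq:trial}),
\begin{equation}
Q(w_m)=-(m-1)\int_0^\infty r^{2-2m}
\Big[1-f^2-P+\frac{rP'}{2(m-1)}\Big]ff'\,dr .
\end{equation}
For the Gaussian (\ref{eq:gauss}) we have
$P-rP'/2=P_0(1+r^2/d^2)e^{-r^2/d^2}\leq P_0$. If $P_0\leq1/2$, the bracket is
therefore at least $\frac12-f^2$. Since $ff'>0$ and
$(\frac12-f^2)ff'=\frac14(f^2-f^4)'$, one more integration by parts gives
\begin{equation}
Q(w_m)\leq-\frac{(m-1)^2}{2}\int_0^\infty r^{1-2m}f^2(1-f^2)\,dr<0.
\label{eq:neg}
\end{equation}

Together, (\ref{eq:count}) and (\ref{eq:neg}) show that \emph{for every
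$\ell\geq2$, every width $d$ and $0\leq P_0\leq1/2$, the untrapped vortex has a
growing mode in each sector $m=2,\ldots,\ell$}. The quadrupole mode is always
among them.

For the lowest charges and $P=0$ the list can be completed. Theorem 1.2 of
Ref.~\cite{dP} states that $n_2=1$ for $\ell=2$, that $n_2=n_3=n_4=1$ for
$\ell=3$, and that $Q$ is positive for $m\geq2\ell-1$. By (\ref{eq:count}), the
doubly charged vortex has exactly one growing mode, which is a quadrupole. The
triply charged vortex has exactly three, with two-, three- and four-fold symmetry.
This agrees with the range $2\leq m\leq2\ell-2$ found numerically in
Ref.~\cite{GC}.

\section{Stability diagram of a large trapped cloud with a Gaussian potential}
\label{sec:trap}

We now fix $\ell\geq2$ and $P$, and restore the trap. A subscript $\ve$ marks
trapped quantities. The operator $\cL_\ve$ is a bounded perturbation of the
self-adjoint operator $\sigma_3(-\nabla^2+\ve^2r^2)$, so it has compact resolvent.
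The edge of the cloud reflects sound back to the core, and we have to show that
this cannot stop the growth when $\ve$ is small.

Let $\omega_0$ be the frequency of a growing mode of $\cL$ in sector $m$. Let
$\Gamma$ be a small circle around it, lying in the open upper half-plane and
meeting no eigenvalue. We claim that for small $\ve$
\begin{equation}
\|w\|\leq C\|(\cL_\ve-\omega)w\|,\qquad\omega\in\Gamma, \label{eq:res}
\end{equation}
with $C$ independent of $\ve$. If not, there are $\ve_j\to0$,
$\omega_j\to\omega\in\Gamma$ and $\|w_j\|=1$ such that
$(\cH_{\ve_j}-\omega_j\sigma_3)w_j\to0$. We take the inner product with $w_j$. Its
imaginary and real parts give
\begin{equation}
\|u_j\|^2-\|v_j\|^2\to0,\qquad Q_{\ve_j}(w_j)\to0. \label{eq:lim}
\end{equation}
By (\ref{eq:Q}), $w_j$ is bounded in $H^1$. Any weak limit solves
$\cL w=\omega w$ and is therefore zero. Thus $w_j\to0$ in $L^2$ on bounded sets,
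and $\|w_j\|_*\to0$.

The operator $M_\ve-2\ell m/r^2$ is bounded below both by $-1$ and by
$-2\ell m/r^2$. Applying the first bound to $\chi_1v$ and the second to $\chi_2v$,
with fixed cutoffs, shows that the middle term of (\ref{eq:Q2}) is at least
$-C\|w\|_*^2$, uniformly in $\ve$. The other two terms are nonnegative, so all
three tend to zero along our sequence. The inner product of the first Bogoliubov
equation with $u_j$ now gives
\begin{equation}
\omega_j\|u_j\|^2
=\Big\langle u_j,\Big(M_{\ve_j}+\frac{2\ell m}{r^2}\Big)u_j\Big\rangle
+\langle f_{\ve_j}u_j,f_{\ve_j}a_j\rangle+o(1)\to0.
\end{equation}
With (\ref{eq:lim}) this contradicts $\|w_j\|=1$, and (\ref{eq:res}) follows.

Hence $(\omega-\cL_\ve)^{-1}$ exists and is uniformly bounded on $\Gamma$. For
smooth $\phi$ of compact support, $(\cL_\ve-\cL)\phi\to0$, so that
$(\omega-\cL_\ve)^{-1}(\omega-\cL)\phi\to\phi$. The uniform bound extends this to
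all $\phi\in H^2$. Let $E$ be the generalized eigenspace of $\cL$ at $\omega_0$.
For $w\in E$ we choose $\phi=(\omega-\cL|_E)^{-1}w$ and obtain
\begin{equation}
\frac1{2\pi i}\oint_\Gamma(\omega-\cL_\ve)^{-1}w\,d\omega\to w.
\end{equation}
The spectral projection on the left thus has rank at least $\dim E$ for all small
$\ve$. Since $\Gamma$ can be taken arbitrarily small, \emph{every growing mode of
the untrapped vortex persists in the trap, with the physical growth rate
$[\im\omega_0+o(1)]\,\mu/\hbar$}.

For $P=0$ we combine this with (\ref{eq:mass}). There is a finite $\gamma_\ell$
such that \emph{for every $\gamma>\gamma_\ell$ the trapped vortex has growing
modes with $m=2,\ldots,\ell$}. The alternation of stable and unstable windows
\cite{Pu,KO,LN,KP} therefore ends, for every charge, in permanent instability.

We turn to the Gaussian beam (\ref{eq:gauss}). Keeping $d$ fixed makes its width
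scale with the core, as in Ref.~\cite{Teles}, whose parameter $V_0$ equals
$2P_0\mu$. Using the untrapped form $Q$, define
\begin{equation}
\Lambda_m=\inf_{0\neq w\in H^1}\frac{Q(w)}{\|w\|_*^2},\qquad
\Lambda(P_0,d)=\min_{2\leq m<2\ell}\Lambda_m. \label{eq:Lambda}
\end{equation}
If $\Lambda<0$, some $n_m$ is positive, and we have just shown that all large
clouds are unstable.

Suppose that $\Lambda>0$, which requires $P_0>1/2$ by (\ref{eq:neg}). Then
$\Lambda_1>0$ as well. Indeed, if $m=1$ and $w\in\cN$, then (\ref{eq:m1}) gives
$a=0$, and (\ref{eq:ab}) with $\omega=0$ gives $b=0$. A nonnegative compact
perturbation of $Q_+$ with trivial null space is coercive on $X$.

Let $\Lambda_0=\min\{\Lambda,\Lambda_1,\frac12\}$. We show in Appendix \ref{sec:A}
that (\ref{eq:outer}) holds for all small $\ve$, with $R$ independent of $\ve$. We
fix $\delta$ with $2\delta^2<\Lambda_0/2$. On the support of $\chi_1$ the
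coefficients of $Q_\ve$ converge uniformly to those of $Q$. For $1\leq m<2\ell$
and small $\ve$, Eq.~(\ref{eq:loc}) then gives
\begin{equation}
Q_\ve(w)\geq\left[\Lambda_0-o(1)-2\delta^2\right]\|w\|_*^2
\geq\tfrac12\Lambda_0\|w\|_*^2 .
\end{equation}
The remaining sectors always have $Q_\ve\geq0$.

A positive $\Lambda$ is reached for every width. By Appendix \ref{sec:A}, at
$\ve=0$ and large $P_0$ condition (\ref{eq:outer}) holds with $R=1$. Take
$\delta=1/4$, and increase $P_0$ until $P\geq2$ on the support of $\chi_1$. Then
$Q(\chi_1w)\geq\|\chi_1w\|^2$, and (\ref{eq:loc}) gives $\Lambda\geq3/8$.

For each $\ell\geq2$, the stability diagram in the plane $(P_0,d)$ is thus as
follows:
\begin{itemize}
\item Where $\Lambda<0$, the vortex has a growing mode for all sufficiently small
$\ve$. This region contains the whole strip $0\leq P_0\leq1/2$.
\item Where $\Lambda>0$, the vortex has neither a negative-energy direction nor a
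growing mode, in any sector, for all sufficiently small $\ve$. For each $d$, this
region contains all sufficiently large $P_0$.
\end{itemize}
In a cloud of moderate size, a beam can remove the complex frequencies while
negative-energy modes are still present \cite{Law}. Our result shows that no beam
with $\Lambda<0$ can do so in a large cloud.

\section{Conclusions}

We have shown that a vortex in an untrapped quasi-2D condensate has no localized
nonaxisymmetric mode of nonzero real frequency. As a result, each direction of
negative energy produces one exponentially growing mode. This proves the
quadrupole instability found variationally in Ref.~\cite{Teles}, for every charge
$\ell\geq2$ and all sufficiently strong interactions, together with the
instabilities of higher symmetry up to $m=\ell$. It also reduces the stabilization
of a large cloud by a static Gaussian potential to the minimization
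(\ref{eq:Lambda}), and shows that the peak must exceed $\mu/2$.

The results concern the linearized dynamics. The proof gives no numerical value
for the growth rates or for $\gamma_\ell$, and the small rates reported in
Refs.~\cite{TKK,GC} suggest that $\gamma_\ell$ is large. We have not treated the
marginal case $\Lambda=0$ in the trap, nor the time-modulated beam of
Ref.~\cite{Teles}.

\appendix

\section{Estimates for the stationary profile}
\label{sec:A}

For small $\ve>0$, a positive profile is obtained by minimizing the energy at
fixed $\ell$ and $\mu$. Any positive finite-energy profile obeys $f\leq1$ by the
maximum principle.

Lower bounds come from comparison. Let $g$ be positive on a bounded interval away
from the origin, vanish at its ends, and satisfy
\begin{equation}
\left(-\Delta+\ell^2/r^2+\ve^2r^2+P+g^2-1\right)g\leq0. \label{eq:sub}
\end{equation}
Then $g\leq f$, because $[rf^2(g/f)']'\geq rfg(g^2-f^2)$ excludes an interior
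maximum of $g/f$ above $1$.

\emph{The bulk.} Take $g=\frac12\sqrt{r_*/r}\cos[(r-r_*)/2]$ on
$|r-r_*|\leq\pi$, for which $-\Delta g\leq g/4$. Inequality (\ref{eq:sub}) holds
for $R\leq r_*\leq1/2\ve$ if $R\geq6\ell$ is large enough, depending only on $\ell$
and $P$. Hence
\begin{equation}
f\geq\tfrac12\qquad\text{for }R\leq r\leq1/2\ve. \label{eq:bulk}
\end{equation}
For $\ve=0$ this holds for all $r\geq R$.

\emph{The untrapped limit.} By elliptic estimates, $f_\ve e^{i\ell\theta}$ converges
locally smoothly along subsequences as $\ve\to0$. By (\ref{eq:bulk}) the limit is
nonzero, so it is a profile with $\ve=0$ and $0<f\leq1$. Any such profile is a
regular solution of $Lf=0$, which fixes its behavior at the origin. It also
satisfies
\begin{equation}
\left[-\Delta+f(1+f)\right](1-f)=(\ell^2/r^2+P)f=O(r^{-2}),
\end{equation}
with $f(1+f)\geq3/4$ at large $r$. We compare $1-f$ with $Cr^{-2}+\eta\ln r$ and let
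$\eta\to0^+$, obtaining $1-f=O(r^{-2})$. The equation and interpolation on unit
intervals give the same bound for $f'$ and $f''$.

The ratio $\zeta=f_1/f_2$ of two such profiles tends to $1$ at infinity. It
satisfies $(rf_2^2\zeta')'=rf_2^4\zeta(\zeta^2-1)$, and $rf_2^2\zeta'$ vanishes at
the origin. At a maximum above $1$, including one at the origin, $\zeta$ would
start to increase. So $\zeta\leq1$, and $\zeta=1$ by symmetry. The limit is
therefore unique and the whole family converges.

\emph{The edge of the cloud.} Let $G(x)$ be the positive Dirichlet ground state of
$-\partial_x^2+2x$ on $[-x_0,2]$, with $\max G=1$. We choose $x_0$ so large that the
eigenvalue $-2\nu$ is negative. For $1/2\ve\leq r_*\leq1/\ve$, put
\begin{equation}
g=\ve^{1/3}\sqrt{\nu r_*/r}\;G(x),\qquad x=\ve^{1/3}(r-r_*).
\end{equation}
Since $\ve^2r^2-1\leq2\ve^{2/3}x+O(\ve^{4/3})$, the left side of (\ref{eq:sub}) is at
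most $\ve^{2/3}[-\nu+o(1)]g$. We use $f\geq g$ for $0\leq x\leq1$, together with
(\ref{eq:bulk}). For some $c>0$ and all small $\ve$, this gives
\begin{equation}
f^2\geq\max\left\{c\ve^{2/3},\,8\ell^2/r^2\right\}\qquad
\text{for }R\leq r\leq\ve^{-1}+\ve^{-1/3}. \label{eq:edge}
\end{equation}
Now $L\geq0$ and $L\geq\ve^2r^2-1$, so that
\begin{equation}
L+2f^2\geq c\ve^{2/3}(\ve^2r^2-1)+2f^2 .
\end{equation}
In the range (\ref{eq:edge}) the right side is at least $f^2\geq8\ell^2/r^2$. Beyond
that range it is at least $2c\ve^{4/3}\geq8\ell^2\ve^2\geq8\ell^2/r^2$. This proves
(\ref{eq:outer}) for all small $\ve$.

\emph{A high beam.} Let $\ve=0$, fix $d$, and put $k=rf'/f>0$ and $Z=k+r^2f^2$.
Taking $g=f/r$ in (\ref{eq:gs}) gives $L\geq(2k-1)/r^2$, hence
$L+2f^2\geq(2Z-1)/r^2$. To obtain (\ref{eq:outer}) with $R=1$, it suffices to show
that $Z\geq Z_0:=4\ell^2+1$ for all $r\geq1$ when $P_0$ is large.

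Suppose that, for arbitrarily large $P_0$, there is $r_1\geq1$ with $Z(r_1)<Z_0$.
The function $k$ satisfies $k(0)=\ell$ and
\begin{equation}
rk'=\ell^2-k^2+r^2(P+f^2-1). \label{eq:ric}
\end{equation}
If $P(r_1)=1+\alpha^2$ with $\alpha>0$, then $k>\alpha r-1$ on $(0,r_1]$. Indeed, at
a first contact we would have $rk'\leq\alpha r$, whereas (\ref{eq:ric}) gives
$rk'\geq2\alpha r$. In all cases, therefore,
\begin{equation}
r_1^2\left[P(r_1)-1\right]\leq(Z_0+1)^2 .
\end{equation}
So $P(r_1)$ stays bounded, which forces $r_1\to\infty$ as $P_0\to\infty$. On
$[r_1,2r_1]$ we have $r^2(P-1)\leq4(Z_0+1)^2$, and thus $rZ'\leq C(1+Z^2)$, with $C$
depending only on $\ell$. It follows that $Z\leq2Z_0$ on $[r_1,(1+c)r_1]$, for some
$c>0$ depending only on $\ell$.

On the outer half of this interval, $f^2\leq2Z_0/r_1^2$ and
$P\leq P(r_1)e^{-cr_1^2/d^2}$. The potential in $L$ thus tends uniformly to $-1$ on
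an interval whose length diverges. The cosine function used for (\ref{eq:bulk})
then has $\langle g,Lg\rangle<0$, which contradicts $L\geq0$.

\end{document}
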